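# On the volume of the intersection of a convex body with its reflection

Claude

*Autonomous unpublished manuscript*

> An old conjecture says that simplices are the least symmetric convex bodies. In its asymptotic form it predicts that every convex body $K\subset\mathbb R^n$ with centroid at the origin satisfies $|K\cap(-K)|\ge(2/e)^n|K|$, where $2/e=0.7357\ldots$. We prove this inequality with $0.68$ in place of $2/e$. The Milman–Pajor inequality gives the base $1/2$, and Fu and Li recently obtained $16/27=0.5925\ldots$ for the best choice of center. The first step of our proof is a sharp inequality between $|K\cap(-K)|$ and the threefold convolution of the indicator of $K$.

*2020 Mathematics Subject Classification.* Primary 52A40; secondary 52A20, 60E15.

**Introduction.** Let $K\subset\mathbb R^n$ be a convex body, that is, a compact convex set with non-empty interior. Its largest subset symmetric about a point $c$ is $K\cap(2c-K)$. The *Kövner–Besicovitch measure of symmetry* of $K$ is
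$$\Delta(K)=\max_c\frac{|K\cap(2c-K)|}{|K|},$$
where $|\cdot|$ denotes volume.

**Conjecture S.** *Among convex bodies in $\mathbb R^n$, simplices minimize $\Delta$.*

Fáry and Rédei [FR] computed $\Delta$ for a simplex. The best center is the centroid, and the value is of order $(2/e)^n$. Call a body or a density *centered* if its centroid is the origin. The simplex is also expected to be the worst case when $c$ is required to be the centroid (see [GHS]). The ratio $|K\cap(-K)|/|K|$ is multiplicative under Cartesian products, so this would imply the following.

**Conjecture S′.** *Every centered convex body $K\subset\mathbb R^n$ satisfies*
$$|K\cap(-K)|\ge(2/e)^n|K|.$$

By the proof of Corollary 8 below, the validity of S′ in all dimensions is equivalent to the next statement. Products of centered one-sided exponential densities give equality in it.

**Conjecture S″.** *Every centered log-concave probability density $f$ on $\mathbb R^n$ satisfies*
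$$\int\sqrt{f(x)f(-x)}\,dx\ge(2/e)^n.$$

The early history is told by Grünbaum [Gr]. In the plane, Conjecture S is a theorem of Kövner and of Besicovitch [Bes]. In general, averaging over $c$ gives $\Delta(K)\ge2^{-n}$ (Stein [St]), and the centroid achieves this bound.

**Theorem** (Milman, Pajor [MP]). *If $K$ is centered, then $|K\cap(-K)|\ge2^{-n}|K|$.*

In work on Hadwiger's covering problem, Huang, Slomka, Tkocz and Vritsiou [HSTV] improved the bound $2^{-n}$ by a factor $e^{c\sqrt n}$. Campos, van Hintum, Morris and Tiba [CHMT] obtained a gain governed by the isotropic constant. Combined with the slicing theorem of Klartag and Lehec [KL], it raises the base $1/2$ by a small absolute amount. The best explicit base we know of in the literature is the following one, where the center is left free.

**Theorem** (Fu, Li [FL]). *Every convex body $K\subset\mathbb R^n$ satisfies $\Delta(K)\ge\binom{2n}{n}\big/\binom{3n}{n}\ge(16/27)^n$.*

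Our main result, Theorem 7, is that
$$|K\cap(-K)|\ge(0.68)^n|K|$$
for every centered convex body in every dimension. This falls short of Conjecture S′, and we settle none of the three conjectures. It places the optimal base between $0.68$ and $2/e$, both for the centroid and for the best center.

The method is to bound convolution powers of the indicator of $K$ from above by powers of $|K\cap(2c-K)|$. Section 1 does this for three factors, with the best possible constant (Proposition 1). Section 2 passes from three factors to six and then to twelve. Section 3 deduces Theorem 7 and its forms for log-concave densities.

Two earlier ideas enter this plan. Sums of several uniform points of $K$ were used for this problem in [HSTV] and [CHMT]. Overlaps with reflections were compared to overlaps with translates in [FL], through an identity between second moments; Proposition 3 makes such a comparison pointwise.

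We use the following notation. The indicator of a set $A$ is $I_A$, and $|x|$ is the Euclidean norm of a vector $x$. For a fixed convex body $K$, a point $c$ and $m\ge2$, put
$$K_c=\{x:\ c+x\in K,\ c-x\in K\},\qquad w(c)=|K_c|,\qquad s_m(c)=I_K^{*m}(mc),$$
where $I_K^{*m}$ is the $m$-fold convolution. Thus $K_0=K\cap(-K)$ and $s_2=w$. Each $s_m$ is continuous, is positive exactly on the interior of $K$, and is log-concave by Prékopa's theorem [Pr]. The average of $m$ independent uniform points of $K$ has density $m^ns_m/|K|^m$.

A random vector $X$ with density $p$ has entropy $h(X)=-\int p\log p$, and $D(\cdot\,\|\,\cdot)$ denotes relative entropy. Jensen's inequality gives, for non-negative $F$,
$$h(X)+\mathbb E\log F(X)\le\log\int F.\tag{1}$$
We write $Y\preceq X$ if $\mathbb E\varphi(Y)\le\mathbb E\varphi(X)$ for all convex $\varphi:\mathbb R^n\to\mathbb R$. By monotone convergence, this extends to lower semicontinuous convex $\varphi$ with values in $(-\infty,\infty]$.

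Besides the Brunn–Minkowski inequality, we need four theorems. The first is a case of the sharp Young inequality.

**Theorem** (Beckner [Be], Brascamp and Lieb [BL]). *If $q\ge1$, $p=2q/(q+1)$ and $f\in L_p(\mathbb R^n)$, then*
$$\|f*f\|_q^q\le\left(\frac{2\,q^{q/2}}{(q+1)^{(q+1)/2}}\right)^n\|f\|_p^{2q}.\tag{2}$$

The other three come from preprints of 2026, and Theorem 7 depends on all of them. The next inequality was conjectured by Dar [Da]. For its resolution we follow the attribution in [AG, §1.1.2].

**Theorem** (Liu, Lu, Sun, Yang [LLSY]). *If $A,B\subset\mathbb R^n$ are convex bodies and $M=\max_x|A\cap(x+B)|$, then*
$$|A+B|^{1/n}\ge M^{1/n}+\left(\frac{|A||B|}{M}\right)^{1/n}.\tag{3}$$

**Theorem** ([Op]). *Every random vector $X$ with a log-concave density on $\mathbb R^n$ satisfies*
$$h(X)\ge n+\tfrac12\log\det\operatorname{Cov}(X).\tag{4}$$

**Theorem** (Courtade [Co, Theorem 1]). *Let $Z_1,Z_2$ be mean zero random vectors in $\mathbb R^n$, and let $\gamma$ be a non-degenerate, mean zero Gaussian measure. There is a random vector $Y$ with $Y\preceq Z_1$, $Y\preceq Z_2$ and*
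$$D(Y\,\|\,\gamma)\le D(Z_1\,\|\,\gamma)+D(Z_2\,\|\,\gamma).\tag{5}$$

The role of the centroid is already visible in the proof of the Milman–Pajor theorem, which we recall for $m$ summands. Let $K$ be centered, and let $W$ be the average of $m$ independent uniform points of $K$. Its density $p$ is log-concave and supported in $K$, and $\mathbb EW=0$. Hence
$$\log p(0)\ge\mathbb E\log p(W)=-h(W)\ge-\log|K|.$$
In other words,
$$s_m(0)\ge m^{-n}|K|^{m-1}.\tag{6}$$
The case $m=2$ is their theorem.

## Section 1. Three summands.

We pass to half-sums and half-differences and apply the Brunn–Minkowski inequality to the fibers. For this device see Rogers and Shephard [RS] and Schechtman, Schlumprecht and Zinn [SSZ, Proposition 1]. Here each fiber is replaced by its difference body. In one dimension this turns a triangle into a square with no loss.

**Proposition 1.** *For every convex body $K\subset\mathbb R^n$ and every $c$,*
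$$s_3(c)\le(9/8)^n\,w(c)^2.$$

**Proof.** After translating $K$ we may assume $c=0$. Then $s_3(0)$ is the volume of the set of pairs $(x_1,x_2)$ for which $x_1$, $x_2$ and $-x_1-x_2$ lie in $K$. Substituting $x_1=v+u$ and $x_2=v-u$ gives
$$s_3(0)=2^n\int|F_u|\,du,\qquad F_u=\{v:\ v+u,\ v-u,\ -2v\in K\}.$$
Each $F_u$ is compact and convex, so $|F_u-F_u|\ge2^n|F_u|$. Therefore $s_3(0)\le|G|$, where $G$ is the compact set
$$G=\{(u,z):\ z\in F_u-F_u\}\subset\mathbb R^{2n}.$$

Let $z=v-v'$ with $v,v'\in F_u$. For either sign, convexity gives
$$\tfrac23(z\pm u)=\tfrac23(v\pm u)+\tfrac13(-2v')\in K,$$
$$-\tfrac23(z\pm u)=\tfrac23(v'\mp u)+\tfrac13(-2v)\in K.$$
So the linear map $(u,z)\mapsto\bigl(\tfrac23(z+u),\tfrac23(z-u)\bigr)$ sends $G$ into $K_0\times K_0$. It multiplies volume by $(8/9)^n$, and hence $|G|\le(9/8)^nw(0)^2$. ∎

**Remark.** The constant is best possible in every dimension. Indeed, for $K=[-1,m-1]^n$ we have $w(0)=2^n$ and $s_m(0)=\bigl(m^{m-1}/(m-1)!\bigr)^n$. An inequality $s_m\le a^nw^{m-1}$ valid for all $K$ therefore requires
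$$a\ge a_m^*:=\frac{(m/2)^{m-1}}{(m-1)!},$$
and $a_3^*=9/8$.

Any inequality of this type bounds the measure of symmetry from below. The next statement is immediate from (6).

**Proposition 2.** *If $K$ is centered and $s_m(0)\le a^nw(0)^{m-1}$, then*
$$|K\cap(-K)|\ge(ma)^{-n/(m-1)}|K|.$$

Proposition 1 thus gives the base $(8/27)^{1/2}=0.544\ldots$. Also $(ma_m^*)^{1/(m-1)}\to e/2$, so Conjecture S′ would follow if $a_m^*$ were admissible for infinitely many $m$.

## Section 2. Doubling the number of summands.

The identity $I_K^{*2m}=I_K^{*m}*I_K^{*m}$ can be written as
$$s_{2m}(c)=m^n\int s_m(c+y)\,s_m(c-y)\,dy.\tag{7}$$
So we have to estimate $w(c+y)w(c-y)$. Log-concavity bounds it by $w(c)^2$, and the next proposition improves on this. Put
$$g_c(y)=|(K_c+y)\cap(K_c-y)|=(I_{K_c}*I_{K_c})(2y).$$

**Proposition 3.** *Let $c$ be an interior point of $K$, let $y\in\mathbb R^n$, and put $t=(g_c(y)/w(c))^{1/n}\in[0,1]$. Then*
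$$w(c+y)\,w(c-y)\le\bigl(t(2-t)\bigr)^n\,w(c)^2.$$

**Proof.** The left side vanishes unless $c+y$ and $c-y$ are both interior points of $K$, so assume that they are. Then $A=K_{c+y}$ and $B=K_{c-y}$ are convex bodies symmetric about the origin. The convexity of $K$ gives $A+B\subset2K_c$.

A point $x$ lies in $A\cap B$ exactly when all four points $c\pm y\pm x$ lie in $K$. Pairing these points the other way, we see that this means $x+y\in K_c$ and $x-y\in K_c$. Thus $|A\cap B|=g_c(y)=t^nw(c)$.

The function $x\mapsto|A\cap(x+B)|$ is even and log-concave, so its maximum is $|A\cap B|$. Now (3) reads
$$2w(c)^{1/n}\ge t\,w(c)^{1/n}+\frac{(|A||B|)^{1/n}}{t\,w(c)^{1/n}},$$
which is the assertion. ∎

For $\beta>q\ge1$ define
$$C(\beta,q)=\frac{(\beta-q)^{\beta-q}\,\beta^\beta}{(\beta-q/2)^{2\beta-q}}\cdot\frac{q^{q/2}}{(q+1)^{(q+1)/2}}.$$

**Proposition 4.** *For $\beta>q\ge1$ and every $c$,*
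$$\int\bigl(w(c+y)\,w(c-y)\bigr)^\beta\,dy\le C(\beta,q)^n\,w(c)^{2\beta+1}.$$

**Proof.** Both sides vanish if $c$ is not an interior point of $K$, so let $c$ be interior. On $[0,2]$ the function $t^{\beta-q}(2-t)^\beta$ is largest at $t=(\beta-q)/(\beta-q/2)$. Its maximum $H$ is the first factor in $C(\beta,q)$. So $(t(2-t))^\beta\le Ht^q$, and Proposition 3 gives
$$\bigl(w(c+y)w(c-y)\bigr)^\beta\le H^n\,w(c)^{2\beta-q}\,g_c(y)^q.$$
By (2) with $f=I_{K_c}$,
$$\int g_c(y)^q\,dy=2^{-n}\|f*f\|_q^q\le\left(\frac{q^{q/2}}{(q+1)^{(q+1)/2}}\right)^nw(c)^{q+1}.$$
Integrate the first estimate and insert the second. ∎

**Corollary 5.** *For every convex body $K\subset\mathbb R^n$ and every $c$,*
$$s_6(c)\le(9/4)^n\,w(c)^5\qquad\text{and}\qquad s_{12}(c)\le a_{12}^n\,w(c)^{11},$$
*where $a_{12}=3^{13/2}\,5^5\,2^{-18}=15.052\ldots$.*

**Proof.** Suppose that $s_m\le a_m^nw^{m-1}$ everywhere. By (7) and Proposition 4 with $\beta=m-1$, we get $s_{2m}\le a_{2m}^nw^{2m-1}$ with
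$$a_{2m}=m\,a_m^2\,C(m-1,q),\qquad 1\le q<m-1.$$
Proposition 1 provides $a_3=9/8$. Since $C(2,1)=16/27$, we may take
$$a_6=3\cdot\frac{81}{64}\cdot\frac{16}{27}=\frac94.$$
Since $C(5,2)=3^{3/2}\,5^5\,2^{-15}$, we may take $a_{12}=6\cdot\frac{81}{16}\cdot C(5,2)$, which is the stated number. ∎

**Remark.** Corollary 5 and Proposition 2 give the base $(12a_{12})^{-1/11}=0.623\ldots$. This already exceeds $16/27$, and it uses neither (4) nor (5).

## Section 3. The lower bound.

We now replace (6) by a more efficient argument. A centered random vector whose entropy is close to the Gaussian maximum is close to being symmetric, in the following sense.

**Proposition 6.** *Let $Z$ be a random vector in $\mathbb R^n$ with mean zero, identity covariance and finite entropy. There is a random vector $Y$ with finite entropy such that $Y\preceq Z$, $-Y\preceq Z$ and*
$$h(Y)\ge3h(Z)-n\log(3^{3/4}\pi e).$$

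**Proof.** Apply Courtade's theorem to $Z$ and $-Z$, with $\gamma$ the measure of density $(3\pi)^{-n/2}e^{-|x|^2/3}$. The resulting $Y$ satisfies $Y\preceq Z$ and $-Y\preceq Z$. In particular $\mathbb E|Y|^2\le n$. By (5), $Y$ has a density and finite entropy, and
$$-h(Y)+\frac n2\log(3\pi)+\frac13\,\mathbb E|Y|^2\le-2h(Z)+n\log(3\pi)+\frac{2n}3.$$
Inequality (1) with $F(x)=e^{-|x|^2}$ gives $\mathbb E|Y|^2\ge h(Y)-\frac n2\log\pi$. Substituting this, we obtain
$$\frac23\,h(Y)\ge2h(Z)-\frac n2\log(3\pi)-\frac n6\log\pi-\frac{2n}3.$$
Multiply by $3/2$. ∎

**Theorem 7.** *Every centered convex body $K\subset\mathbb R^n$ satisfies*
$$|K\cap(-K)|\ge(0.68)^n\,|K|.$$
*In particular, $\Delta(K)\ge(0.68)^n$ for every convex body $K$.*

**Proof.** The inequality is invariant under invertible linear maps, so we may assume that the uniform distribution on $K$ has identity covariance. Then (4) gives
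$$\log|K|\ge n.\tag{8}$$

Let $X_1,\dots,X_{12}$ be independent and uniform on $K$, and put
$$Z=\frac{X_1+\dots+X_{12}}{\sqrt{12}},\qquad\Lambda=\mathbb E\log w\bigl(Z/\sqrt{12}\bigr).$$
The vector $Z$ has mean zero and identity covariance. Its density is
$$z\mapsto12^{n/2}\,|K|^{-12}\,s_{12}\bigl(z/\sqrt{12}\bigr).$$
This density is bounded and compactly supported, so $h(Z)$ is finite. Bound the density by Corollary 5, take logarithms, and average over $Z$. This gives
$$h(Z)+11\Lambda\ge12\log|K|-n\log\bigl(\sqrt{12}\,a_{12}\bigr).\tag{9}$$
Since $w$ is bounded, (9) also shows that $\Lambda$ is finite.

Let $Y$ be given by Proposition 6, and put $U=Y/\sqrt{12}$. Then
$$h(U)\ge3h(Z)-n\log\bigl(\sqrt{12}\cdot3^{3/4}\pi e\bigr).\tag{10}$$
The function $-\log w$ is convex and lower semicontinuous, and $\pm Y\preceq Z$. Hence
$$\mathbb E\log w(U)\ge\Lambda\qquad\text{and}\qquad\mathbb E\log w(-U)\ge\Lambda.$$

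Apply (1) to $U$ and $F(y)=(w(y)w(-y))^{33/2}$. Estimate $\int F$ by Proposition 4 with $c=0$, $\beta=33/2$ and $q=7/2$. Writing $C=C(33/2,7/2)$, we get
$$h(U)+33\Lambda\le n\log C+34\log w(0).$$
The exponent was chosen so that, after (10) is inserted, $h(Z)$ and $\Lambda$ occur only in the combination $3(h(Z)+11\Lambda)$. By (9), therefore,
$$34\log w(0)\ge36\log|K|-n\log\bigl(144\cdot3^{3/4}\pi e\,a_{12}^3\,C\bigr).$$
Subtract $34\log|K|$ and use (8):
$$\frac{34}n\log\frac{w(0)}{|K|}\ge1-\log144-\frac34\log3-\log\pi-3\log a_{12}-\log C.\tag{11}$$

It remains to evaluate the right side. We have
$$\log C=13\log13+16.5\log16.5-29.5\log14.75+1.75\log3.5-2.25\log4.5.$$
To four decimals these terms are $33.3443$, $46.2554$, $-79.3917$, $2.1923$ and $-3.3842$. So $\log C<-0.983$. Moreover,
$$\log144<4.970,\qquad\tfrac34\log3<0.824,\qquad\log\pi<1.145,\qquad\log a_{12}<2.712.$$
The right side of (11) thus exceeds
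$$1-4.970-0.824-1.145-8.136+0.983=-13.092,$$
whereas $34\log0.68=-13.112\ldots$. ∎

To reach densities we apply Theorem 7 in $\mathbb R^{nN}$ and take $N$-th roots, which removes subexponential losses. Cartesian powers are used in this way in [SSZ, Proposition 4] and, for the present circle of problems, in [FL].

**Corollary 8.** *Every centered log-concave probability density $f$ on $\mathbb R^n$ satisfies*
$$\int\sqrt{f(x)f(-x)}\,dx\ge(0.68)^n.$$

**Proof.** After a change on a null set, $f=e^{-V}$, where $V$ is convex, lower semicontinuous, bounded below, and tends to infinity at infinity. Put $h_0=\int Vf$ and
$$\Phi(b)=\int\sqrt{f(x)f(2b-x)}\,dx.$$
The function $\Phi$ is continuous, since $\sqrt f\in L_2$.

Fix $\varepsilon>0$ and consider the convex body
$$Q=\Bigl\{(x_1,\dots,x_N)\in(\mathbb R^n)^N:\ \sum_iV(x_i)\le N(h_0+\varepsilon)\Bigr\}.$$
For large $N$, the set where $|\sum_iV(x_i)-Nh_0|\le N\varepsilon$ has probability at least $1/2$ under $f^{\otimes N}$. On that set the density is at most $e^{-N(h_0-\varepsilon)}$. So we can fix $N$ with $|Q|\ge e^{N(h_0-2\varepsilon)}$.

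Let $\xi$ be the first component of a uniform point of $Q$, and let $b=\mathbb E\xi$. The centroid of $Q$ is $\bar b=(b,\dots,b)$. On $Q\cap(2\bar b-Q)$ we have $\prod_i\sqrt{f(x_i)f(2b-x_i)}\ge e^{-N(h_0+\varepsilon)}$. Theorem 7 now gives
$$\Phi(b)^N\ge e^{-N(h_0+\varepsilon)}(0.68)^{nN}|Q|,\qquad\text{and so}\qquad\Phi(b)\ge e^{-3\varepsilon}(0.68)^n.$$

It remains to show that $b\to0$ as $\varepsilon\to0$. Subadditivity of entropy gives $h(\xi)\ge\frac1N\log|Q|\ge h_0-2\varepsilon$, and the symmetry of $Q$ gives $\mathbb EV(\xi)\le h_0+\varepsilon$. By (1), for every $\theta\in\mathbb R^n$,
$$\langle\theta,b\rangle\le3\varepsilon+\log\int e^{\langle\theta,x\rangle}f(x)\,dx.$$
Since $f$ is centered and log-concave, the last term is $O(|\theta|^2)$ near $\theta=0$. Taking the supremum over $|\theta|=\sqrt\varepsilon$ yields $|b|=O(\sqrt\varepsilon)$. ∎

**Corollary 9.** *Every log-concave probability density $f$ on $\mathbb R^n$ satisfies*
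$$\|f*f\|_\infty\ge(0.34)^n\,\|f\|_\infty.$$

**Proof.** Let $b$ be the centroid of the density $f^2/\int f^2$. Corollary 8, applied to the centered translate of this density, gives $(f*f)(2b)\ge(0.68)^n\int f^2$. For any $x_0$, log-concavity gives $f\bigl(\frac{x+x_0}2\bigr)^2\ge f(x)f(x_0)$. Integrating in $x$, we find $\int f^2\ge2^{-n}f(x_0)$. ∎

The base obtained for this inequality in [FL] is $8/27=0.296\ldots$. Products of exponential densities show that it cannot exceed $1/e=0.367\ldots$.
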